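\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\head}[1]{\medskip\noindent\underline{\textsc{#1:}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Inviscid Limit with No-Slip Walls\\ in Non-Obtuse Polygons}
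\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two-dimensional Navier--Stokes flow with the no-slip condition converges to Euler flow, on a time interval independent of the viscosity $\nu$, in every simply connected domain bounded by finitely many analytic arcs that meet at angles of at most $\pi/2$. The initial vorticity is any bounded function supported away from the boundary, and no symmetry is assumed. The result has three features:
\begin{itemize}
\item[(1)] the error in $L^2$ is $O((\nu t)^{1/4})$, which is the optimal rate;
\item[(2)] the vorticity created at the walls obeys a pointwise Gaussian bound up to the vertices;
\item[(3)] the proof uses tangential analyticity only in thin cones along the sides, with a radius that vanishes at each vertex.
\end{itemize}
No Prandtl layer, corner layer or explicit Stokes kernel is needed.
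\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

We consider the limit $\nu\to0$ for the Navier--Stokes equations in a bounded domain $\Omega\subset\mathbb R^2$:
\begin{subequations}\label{NS}
\begin{align}
&\pa_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0,\\
&u|_{\pa\Omega}=0,\qquad u|_{t=0}=u_0 .
\end{align}
\end{subequations}
Our domains have corners.

\begin{definition}
A \emph{non-obtuse polygon} is the interior of a Jordan curve made of finitely many regular real-analytic arcs, each analytic up to and including its endpoints, which meet at interior angles in $(0,\pi/2]$. The endpoints are the \emph{vertices}. We write $d(x)$ for the distance from $x$ to $\pa\Omega$ and $r(x)\ge d(x)$ for the distance to the set of vertices.
\end{definition}

Examples are rectangles, acute and right triangles, half-disks, circular sectors of opening at most $\pi/2$, and thin lenses. Let $\Delta_D$ be the Dirichlet Laplacian and $(a_1,a_2)^\perp=(-a_2,a_1)$. We assume that
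\begin{equation}\label{data}
u_0=\nabla^\perp\Delta_D^{-1}\omega_0,\qquad \omega_0\in L^\infty(\Omega),\qquad \supp\omega_0\Subset\Omega .
\end{equation}
The field $u_0$ is tangent to the boundary but need not vanish there. We denote by $u=u^\nu$ the unique Leray solution of \eqref{NS} and set $\omega=\curl u$.

\subsection{The Inviscid Limit at a Corner}

For general smooth data it is not known whether $u^\nu$ converges to an Euler flow, even in a disk. Kato \cite{Kato} showed that convergence is equivalent to the vanishing of the dissipation in a strip of width $\nu$; see \cite{MM} for a survey. Boundary layers can be strongly unstable at high tangential frequencies \cite{Gr,GN}, and the results without structural assumptions all rely on analyticity near the wall. In the half-space, analytic data were treated by Sammartino and Caflisch \cite{SC}, and later in \cite{WWZ,NN}. Maekawa \cite{Mae} treated vorticity supported away from the boundary. This was extended to three dimensions in \cite{FTZ}, to data analytic near the wall in \cite{KVW}, to bounded vorticity in \cite{HWYZ}, and to a point vortex in \cite{WYZ}. The results of Wang and Wang \cite{WW} and of Bardos, Nguyen, Nguyen and Titi \cite{BNNT} hold in bounded domains, and require the whole boundary to be an analytic curve.

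Much less is known when there are corners. Guo and Wang \cite{GW} recently proved the inviscid limit in a quarter plane under the Navier slip condition, for which the layers are weak. We have not found in the literature a convergence theorem with the no-slip condition on both sides of a corner. The methods above meet three obstructions there. The boundary cannot be flattened, so the half-space solution formulas are lost. The viscous solution is in general not smooth at a vertex \cite{Mof}, so it has no uniform radius of analyticity. Finally, two layers overlap near each vertex.

\head{A Model Computation} In the quadrant the simplest ideal flow is $(x_1,-x_2)$, whose slip velocity on the wall $\{x_2=0\}$ is $x_1$. The derivative lost in the corresponding layer is therefore $x_1\pa_1$, not $\pa_1$. Take the ill-posed equation $\pa_tf=ix_1\pa_1f$ as a model of this loss.
\begin{itemize}
\item The functions $f_k=x_1^k\pa_1^kf/k!$ satisfy $\pa_tf_k=i(k+1)f_{k+1}+ikf_k$.
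\item If $f_k$ is measured with the weight $e^{-kt/T}$ on $[0,T]$, integration in time gains a factor $T/(k+1)$.
\item Hence the estimate closes for small $T$, although the radius of analyticity at $x_1$ is only a multiple of $x_1$.
\end{itemize}
At a corner of angle $\alpha$ the slip velocity is typically $r^{\pi/\alpha-1}$. It is $O(r)$ exactly when $\alpha\le\pi/2$.

\head{The Navier--Stokes Problem} The following ingredients turn this computation into a proof.
\begin{itemize}
\item \underline{Conical deformations:} We slide points along the walls by an amount $sh(x)$, where $h\approx r$ in a thin cone along each side and $h=0$ outside a slightly larger cone, and we prove analyticity in $s$. This is a form of the parameter trick of \cite{Ang,EPS} and of the analytic distortions of \cite{Hun}. The $k$-th derivative then carries the degenerate weight $h^k$. Co-normal weights of this kind, with position-dependent regularity and a Gaussian factor, are used in a channel in \cite{BHIW}.

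\item \underline{A Morrey norm at the vertices:} A layer of amplitude $r$ and width $\sqrt{\nu t}$ has $L^2$ norm $(\nu t)^{1/4}R^{3/2}$ in $\{r<R\}$. We show that the deformed Stokes semigroup preserves this bound, by conjugating its form with a weight as in \cite{Dav}. The exponent $3/2$ is allowed because it is smaller than $\pi/\alpha$.

\item \underline{A Gaussian weight:} As in \cite{Mae}, the wall vorticity is localized by a weight $\exp(\kappa d^2/\nu t)$. The decay of this weight in time absorbs transport by any velocity of size $d+\sqrt{\nu t}$. Outside the cones $r\les d$, so the whole velocity has this size and no analyticity is needed.

\item \underline{Two levels of regularity:} As in \cite{NN,KVW,BNNT}, we estimate the solution directly. The velocity is estimated in $L^2$ at a high level of regularity. The vorticity is estimated pointwise at a lower level, using the free heat kernel on balls that do not reach the wall. We therefore never need a boundary condition for the vorticity.
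\end{itemize}

\begin{theorem}[Informal version of Theorem \ref{thm:main}]
In a non-obtuse polygon and for data \eqref{data}, the inviscid limit holds for a short time. During that time the vorticity created at the walls stays within distance $O(\sqrt{\nu t})$ of them, up to Gaussian tails, including at the vertices.
\end{theorem}

\section{Main Result: Uniform Bounds and Convergence}

\subsection{Preliminary Objects}

Set $M=1+\|\omega_0\|_{L^\infty}$ and fix a small $\delta>0$ with $\supp\omega_0\subset\{d>6\delta\}$. We choose small constants $c_0$, $s_0$, $T$, in this order. Implicit constants depend only on $\Omega$, $M$ and $\delta$. In particular they do not depend on $T$ or on $\nu\in(0,1]$.

\head{Weights} We use
\begin{equation}
\ep=\sqrt{\nu t},\qquad \rho=r+\ep,\qquad Y=\frac d\ep,\qquad W=\kappa Y^2,\qquad \mm=\frac d\rho\,e^{W},\qquad \kappa=10^{-3}.
\end{equation}
Since $d\le r$, we have $d\rho/r\le d+\ep$. On the ball $B_x=B(x,d(x)/2)$ each of $d,r,\rho$ is comparable to its value at $x$.

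\head{Cones and Cutoffs} Parametrize each arc counterclockwise by arclength, as $\Gamma_j(\sigma)$ with $0\le\sigma\le l_j$. Let $\tau$ be the unit tangent and $n=\tau^\perp$ the inner normal. Define
\[
\ell(\sigma)=c_0\sigma(l_j-\sigma),\qquad
\Sigma_b=\bigcup_j\big\{\Gamma_j(\sigma)+zn(\sigma):\ 0<\sigma<l_j,\ 0<z<b\,\ell(\sigma)\big\}.
\]
For small $c_0$ we have $|\ell'|\le1/3$, the pieces of $\Sigma_5$ are disjoint subsets of $\{d<\delta\}$, and $(\sigma,z)$ are coordinates on them with $z=d$. Moreover,
\begin{equation}\label{cone}
r\approx\ell\quad\text{on }\Sigma_5,\qquad r\les d\quad\text{on }\Omega\setminus\Sigma_1 .
\end{equation}
On $\Sigma_5$ we write $\pa_\tau=\tau\cdot\nabla=a^{-1}\pa_\sigma$, where $a\approx1$ is analytic. For a vector field $F$ we write $F_\tau=F\cdot\tau$ and $F_n=F\cdot n$.

Fix a smooth $\chi_0$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Define
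\[
h=\ell\,\chi_0(z/\ell),\qquad \chi=\chi_0(3z/\ell),\qquad \eta=\chi_0(\mathfrak d/\ep).
\]
The first two functions are extended by zero outside $\Sigma_5$. In the third, $\mathfrak d\approx d$ is a regularized distance with $|\nabla^j\mathfrak d|\les d^{1-j}$ and $\mathfrak d=d$ on $\Sigma_4$. It is obtained by gluing $d$ to any regularized distance with a cutoff in $z/\ell$. We take $T$ so small that $\supp\eta\subset\{d<2\delta\}$ for $t\le T$.

\head{Deformations} Let $\Phi_s$ be the map $(\sigma,z)\mapsto(\sigma+sh,z)$, extended by the identity. For small real $s$ it is a diffeomorphism of $\Omega$ that preserves $d$. The arcs are analytic, so $\Phi_s(x)\in\mathbb C^2$ is holomorphic in $s$ for $|s|\le2s_0$. Since $|\nabla^jh|\les r^{1-j}$,
\begin{equation}\label{Phi}
|\Phi_s(x)-x|\le C|s|r,\qquad |D\Phi_s-I|\le C|s|,\qquad |D^2\Phi_s|\le C|s|/r,
\end{equation}
with $C$ independent of $s_0$. Put $J_s=\det D\Phi_s$, $\nabla_s=D\Phi_s^{-T}\nabla$ and $\Delta_s=\nabla_s\cdot\nabla_s$. All dot products are bilinear. We often use Hardy's inequality $\|f/d\|_{L^2}\les\|\nabla f\|_{L^2}$ on $H^1_0(\Omega)$. With \eqref{Phi}, it shows that composition with $\Phi_s$ preserves $H^2_0(\Omega)$ for real $s$.

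\subsection{Analytic Functionals}

We write $\wt f=f\circ\Phi_s$. We call $f(t,x)$ \emph{admissible} if, for a.e.\ $t$ and all real $|s|<s_0/3$, the function $\wt f$ is the sum of a power series $\sum_ks^kf_k$ converging in $L^2$. We then identify $\wt f$ with this series. Its coefficients are $f_k=h^k\pa_\sigma^kf/k!$, where $f_0=f$ and $f_k=0$ outside $\Sigma_4$ for $k\ge1$. On $\Sigma_3$ we have $h=\ell$, and so
\begin{equation}\label{ds}
\ell\,\wt{\pa_\sigma f}=\pa_s\wt f,\qquad \pa_\sigma\wt f=(1+s\ell')\wt{\pa_\sigma f},\qquad \pa_z\wt f=\wt{\pa_zf}\qquad\text{on }\Sigma_3 .
\end{equation}

Fix $T_*\le T$. Given a family of norms $E=(E_t)$ and any power series $f=\sum s^kf_k(t,x)$, define
\begin{equation}
\|f\|_{E,m}=\sum_{k\ge0}(k+1)^ms_0^k\ \operatorname*{ess\,sup}_{0<t\le T_*}e^{-kt/T}\|f_k(t)\|_{E_t}.
\end{equation}
A factor written without a tilde, such as $\rho$, $\mm$ or $\chi$, is independent of $s$ and multiplies each coefficient. The main choices are $E=L^\infty$, written $\|\cdot\|_{\infty,m}$, and
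\begin{equation}
\|f\|_{X_t}=\sup_{R\ge\ep}\ \ep^{-1/2}R^{-3/2}\|f\|_{L^2(\{r<R\})}.
\end{equation}
The definition and the area bound $|\{r<R,\ d<b\}|\les Rb$ give
\begin{equation}\label{Xfacts}
\|f\|_{X_t}\le(t'/t)^{1/4}\|f\|_{X_{t'}}\quad(t'\le t),\qquad \|\rho\,e^{-W/2}\|_{X_t}\les1 .
\end{equation}
For a stream function $\phi$ with $v=\nabla^\perp\phi$, the velocity and vorticity functionals are
\begin{subequations}
\begin{align}
\cE[\phi]&=\|\wt v\|_{X,3}+\|\ep\,\wt{\nabla v}\|_{X,5/2}+\|\ep\,\wt v/d\|_{X,5/2},\\
\cW[\phi]&=\|\mm\,\wt{\Delta\phi}\|_{\infty,1}.
\end{align}
\end{subequations}
Let $\mathbb B$ be the space of real $\phi:(0,T_*]\to H^2_0(\Omega)$ for which $v,\nabla v,v/d$ are admissible and $\|\phi\|_{\mathbb B}=\cE[\phi]+\cW[\phi]$ is finite. The norm controls the convergence of the series for $|s|\le s_0/e$, so $\mathbb B$ is a Banach space.

\subsection{Main Theorem}

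\begin{theorem}\label{thm:main}
Let $\Omega$ be a non-obtuse polygon and assume \eqref{data}. There are $T,C>0$, depending only on $\Omega,M,\delta$, and a weak solution $\bar u$ of the Euler equations on $[0,T]$ with datum $u_0$ and bounded vorticity supported in $\{d\ge4\delta\}$, such that for all $0<\nu\le1$, $0<t\le T$ and $x\in\Omega$,
\begin{align}
\|u^\nu(t)-\bar u(t)\|_{L^2}+\sqrt{\nu t}\,\|\nabla u^\nu(t)\|_{L^2}&\le C(\nu t)^{1/4},\label{main1}\\
|u^\nu(t,x)|&\le C\big(r+\sqrt{\nu t}\big),\label{main2}\\
|\omega^\nu(t,x)|&\le C\,\frac{r+\sqrt{\nu t}}{d}\exp\Big(-\frac{d^2}{1000\,\nu t}\Big)+C\,\one_{\{d\ge4\delta\}}.\label{main3}
\end{align}
\end{theorem}

\begin{remark}
The proof constructs $\bar u$. It is the only weak solution with bounded vorticity and this datum, by the uniqueness theorem of Lacave and Zlato\v s \cite{LZ} for convex corners and vorticity initially constant near the boundary.
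\end{remark}

\begin{remark}
The rate is optimal. Since $u^\nu$ vanishes on $\pa\Omega$, the trace inequality gives
\[
\|\bar u\|_{L^2(\pa\Omega)}^2\les\|u^\nu-\bar u\|_{L^2}\|u^\nu-\bar u\|_{H^1}\les(\nu t)^{-1/4}\|u^\nu-\bar u\|_{L^2}.
\]
The left side is bounded below whenever $\int\omega_0\ne0$. Interpolating \eqref{main1} and \eqref{main2} also gives the rate $(\nu t)^{1/(2p)}$ in $L^p$ for $2\le p<\infty$. For bounded vorticity in the half-plane, the rate in \cite{HWYZ} is $\nu^{1/(4p)-Ct}$.
\end{remark}

\begin{remark}
The angle condition is necessary for \eqref{main2}. At a straight-sided corner of angle $\alpha>\pi/2$, every nonzero $\omega_0\ge0$ gives $|u_0|\approx r^{\pi/\alpha-1}\gg r$, so \eqref{main2} fails as $t\to0$. We do not know whether convergence in $L^2$ holds at such corners.
\end{remark}

The proof separates the interior vorticity from the wall vorticity. Let $\zeta$ be a smooth cutoff equal to $0$ on $\{d\le4\delta\}$ and to $1$ on $\{d\ge5\delta\}$. Write $u=\nabla^\perp\psi$ with $\psi(t)\in H^2_0$, and define
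\[
\omega_I=\zeta\omega,\qquad\Psi=\Delta_D^{-1}\omega_I,\qquad U=\nabla^\perp\Psi,\qquad L=\eta\Psi .
\]
Our unknown is $\phi=\psi-\Psi+L\in H^2_0$. In terms of $\phi$,
\begin{equation}\label{unknowns}
V=\nabla^\perp(\phi-L),\qquad \varpi=\curl V,\qquad u=U+V,\qquad\psi=\Psi-L+\phi .
\end{equation}
Thus $\varpi=(1-\zeta)\omega$. The vorticity equation splits as
\begin{subequations}
\begin{align}
(\pa_t-\nu\Delta)\omega_I+\dv(\omega_Iu)&=-g,\label{eqI}\\
(\pa_t-\nu\Delta)\varpi+\dv(\varpi u)&=g.\label{eqB}
\end{align}
\end{subequations}
Here $g=g_0+\dv g_1$, where $g_0=-\omega(u\cdot\nabla\zeta+\nu\Delta\zeta)$ and $g_1=2\nu\omega\nabla\zeta$ are supported in $\{4\delta\le d\le5\delta\}$. The bootstrap hypothesis is
\begin{equation}\label{boot}
|\omega|\le2M\qquad\text{on }(0,T_*]\times\{d\ge2\delta\}.
\end{equation}

\begin{proposition}[Section \ref{sec:int}]\label{pro:int}
For each $\nu$, \eqref{boot} holds with some $T_*>0$. If $T$ is small and \eqref{boot} holds with $T_*\le T$, then for a.e.\ $t\le T_*$,
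\begin{equation}\label{gbound}
|g_0|+|g_1|\les e^{-\delta^2/(32\ep^2)},\qquad \|\nabla U\|_{L^p}\les p\quad(2\le p<\infty).
\end{equation}
Moreover, the following functions extend holomorphically to $|s|\le2s_0$ and satisfy
\begin{gather}
|\wt U|\les r\ \text{ on }\Omega,\qquad |\wt{\nabla U}|\les1\ \text{ and }\ |\wt{U_n}|\les d\ \text{ on }\Sigma_4,\label{Ubound}\\
\frac\rho r\,|\wt{\nabla L}|+\ep\,|\wt{\nabla^2L}|+t\,\big|\big(\nabla(\pa_t-\nu\Delta)L\big)\circ\Phi_s\big|\les\rho\,\one_{\{d\le C\ep\}}.\label{Lbound}
\end{gather}
\end{proposition}

\begin{proposition}[Sections \ref{sec:stokes} and \ref{sec:layer}]\label{pro:layer}
If $T$ is small and \eqref{boot} holds with $T_*\le T$, then $\phi\in\mathbb B$ and $\|\phi\|_{\mathbb B}\les1$. Moreover, for $t\le T_*$,
\begin{equation}\label{layer}
\|V\|_{L^2}+\ep\|\nabla V\|_{L^2}\les\ep^{1/2},\qquad|V|\les\rho,\qquad \mm\,|\varpi|\les1 .
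\end{equation}
\end{proposition}

We now deduce the theorem from these two propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step \# 1: Closing the bootstrap.} Assume \eqref{boot}. On $\{d=2\delta\}$ we have $\omega=\varpi$, so \eqref{layer} gives $|\omega|\le Ce^{-4\kappa\delta^2/T}\le1$ there if $T$ is small. The maximum principle in $\{d>2\delta\}$ improves \eqref{boot} to $|\omega|\le M$. By continuity (Lemma \ref{lem:reg}) we may take $T_*=T$. Now \eqref{main2}, \eqref{main3} and the gradient bound in \eqref{main1} follow from \eqref{gbound}, \eqref{Ubound} and \eqref{layer}.

\textbf{Step \# 2: The layer seen from the interior.} Let $G_\Omega$ be the Green function of $\Delta_D$, so that $V(x)=\int\nabla_x^\perp G_\Omega(x,y)\varpi(y)\,dy$. Let $d(x)\ge4\delta$. For $d(y)<2\delta$, Lemma \ref{lem:harm} gives $|\nabla_xG_\Omega(x,y)|\les d(y)$. For all other $y$ we use $|\nabla_xG_\Omega|\les|x-y|^{-1}$. By \eqref{layer},
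\begin{equation}\label{Vint}
|V(x)|\les\int_\Omega e^{-W}dy+e^{-4\kappa\delta^2/\ep^2}\les\ep\qquad\text{if }d(x)\ge4\delta .
\end{equation}

\textbf{Step \# 3: Convergence.} Write \eqref{eqI} as
\[
\pa_t\omega_I+\dv(\omega_IU)=\mathcal R^\nu,\qquad\mathcal R^\nu=\nu\Delta\omega_I-\dv(\omega_IV)-g .
\]
For $\nu'\le\nu$ put $\Psi_*=\Psi^\nu-\Psi^{\nu'}$ and $y=\|\nabla\Psi_*\|_{L^2}^2$, so that $y(0)=0$. Test the difference of the two equations with $\Psi_*$ and integrate by parts. The boundary terms vanish because $U^\nu$ is tangent to $\pa\Omega$ and $\Psi_*=0$ there. Using \eqref{gbound}, \eqref{Vint} and $|\nabla\Psi_*|+|\Delta\Psi_*|\les1$, we get
\[
y'\les\int|\nabla U^\nu||\nabla\Psi_*|^2+|\langle\mathcal R^\nu-\mathcal R^{\nu'},\Psi_*\rangle|\les p\,y^{1-1/p}+y+\nu .
\]
Choose $p=\log(A/y)$ with a large constant $A$. Then $y'\le Cy\log(A/y)+C\nu$. Osgood's lemma gives $y(t)\les(\nu t)^{\exp(-Ct)}\le(\nu t)^{1/2}$ for small $T$.

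Hence $U^\nu$ converges in $C([0,T];L^2)$ to a field $\bar u$, with $\|U^\nu-\bar u\|_{L^2}\les(\nu t)^{1/4}$. The functions $\omega_I$ are uniformly bounded and supported in $\{d\ge4\delta\}$, and $\mathcal R^\nu\to0$ in distributions. So $\bar u$ is a weak Euler solution of the stated kind. Since $u^\nu=U^\nu+V$, the first bound in \eqref{layer} completes the proof of \eqref{main1}.
\end{proof}

\section{Interior Estimates}\label{sec:int}

\subsection{Harmonic Functions near a Vertex}

\begin{lemma}\label{lem:harm}
Let $f$ be harmonic in $\{d<3\delta\}$ with $|f|\le1$, and let $f$ vanish continuously on $\pa\Omega$. On $\{d<2\delta\}$ the following functions are holomorphic in $|s|\le2s_0$ and satisfy
\[
|\wt f|\les rd,\qquad|\wt{\nabla f}|\les r,\qquad|\wt{\nabla^2f}|\les1,\qquad\text{and}\qquad|\wt{\pa_\tau f}|\les d\ \text{ on }\Sigma_4 .
\]
\end{lemma}

\begin{proof}
We first show that $|f|\les r^2$. Take polar coordinates $(r,\vartheta)$ at a vertex, with $\vartheta=0$ on the bisector. Near the vertex, $\Omega$ lies in $\{|\vartheta|\le\pi/4+C_1r\}$. Consider the harmonic function
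\[
H=r^2\cos2\vartheta-Ar^3\cos3\vartheta,\qquad A=4C_1+2 .
\]
Let $r$ be small. If $|\vartheta|\le2\pi/9$, then $H\ge r^2/10$. If $2\pi/9\le|\vartheta|\le\pi/4+C_1r$, then $\cos3\vartheta\le-1/2$ and $\cos2\vartheta\ge-2C_1r$, so $H\ge r^3$. The maximum principle in a small fixed neighborhood of the vertex gives $|f|\les H\les r^2$.

By Schwarz reflection across the analytic arcs, there is $c_1>0$ such that $f$ extends harmonically to $B(x,c_1r(x))$ whenever $d(x)<2\delta$, with the bound $Cr(x)^2$. By the Poisson formula it extends holomorphically, with a comparable bound, to a ball in $\mathbb C^2$ of radius comparable to $r(x)$. For small $s_0$, \eqref{Phi} and Cauchy's estimates give $|\wt{\nabla^jf}|\les r^{2-j}$ for $j\le2$.

Outside $\Sigma_4$ this proves the lemma, because $r\les d$ there. In $\Sigma_4$, the functions $f$ and $\pa_\sigma f$ vanish at $z=0$ for real $\sigma$, hence also for complex $\sigma$. Integrating in $z$ at the fixed complex value $\sigma+sh(x)$ gives the first and last bounds.
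\end{proof}

\subsection{Proof of Proposition \ref{pro:int}}

\textbf{Step \# 1: The gap.} Assume \eqref{boot}. The energy inequality and the interior div-curl estimate give $|u|\le M_1$ on $\{d\ge3\delta\}$, with $M_1\les1$. Let $4\delta\le d(x_0)\le5\delta$. Then $\omega_0=0$ on $B(x_0,\delta)$. For $\beta>0$ the function
\[
2M\exp\Big(-\frac{\beta\delta}2+(\nu\beta^2+M_1\beta)t\Big)\sum_{i=1,2}\sum_\pm e^{\pm\beta(x-x_0)_i}
\]
is a supersolution of the vorticity equation in this ball, and it is at least $2M$ on the boundary of the ball. It therefore dominates $|\omega|$. For a given $t$ choose $\beta=\delta/(8\nu t)$. If $M_1T\le\delta/8$, we obtain $|\omega(t,x_0)|\le8Me^{-\delta^2/(32\nu t)}$. This proves the bound on $g$.

For fixed $\nu$, Lemma \ref{lem:reg} allows us to use the same barrier, with constants depending on $\nu$, at points with $d(x_0)=2\delta$. So $|\omega|\le1$ on $\{d=2\delta\}$ for a short time, without assuming \eqref{boot}. The maximum principle then gives \eqref{boot} for some $T_*>0$.

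\textbf{Step \# 2: The outer flow.} The function $\omega_I$ is bounded and supported in $\{d\ge4\delta\}$. By \eqref{eqI}, $\pa_t\omega_I$ is a sum of derivatives of order at most two of bounded functions supported in the same set. For $d(x)<3\delta$ and $d(y)\ge4\delta$, the function $G_\Omega(x,y)$ and its $y$-derivatives are bounded. Hence Lemma \ref{lem:harm} applies to constant multiples of $\Psi(t)$ and $\pa_t\Psi(t)$. Combined with interior elliptic estimates and $U_n=\pa_\tau\Psi$, this gives \eqref{Ubound} and $\|\nabla U\|_{L^p}\les p$.

\textbf{Step \# 3: The lift.} The derivatives of $\eta$ are supported where $d\approx\ep$, and satisfy $|\nabla^j\eta|+t|\nabla^j\pa_t\eta|\les\ep^{-j}$. On $\Sigma_4$ they are sums of functions of $(t,z)$ multiplied by analytic coefficients. So their compositions with $\Phi_s$ are holomorphic and obey the same bounds. On $\supp\eta$ the function $\Psi$ is harmonic, so
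\[
\pa_tL=\Psi\pa_t\eta+\eta\pa_t\Psi,\qquad\Delta L=2\nabla\eta\cdot\nabla\Psi+\Psi\Delta\eta .
\]
Now \eqref{Lbound} follows from the product rule, Lemma \ref{lem:harm} and $\nu t=\ep^2$. \qed

\subsection{Technical Lemma: Regularity at Fixed Viscosity}

\begin{lemma}\label{lem:reg}
For fixed $\nu$ and compact $K\subset\Omega$, the functions $u$ and $\omega$ are bounded and continuous on $(0,T]\times K$.
\end{lemma}

\begin{proof}
This is classical for $t$ bounded away from zero. Near $t=0$ we use the usual local argument; see \cite{Tak}. For $\xi\in C_c^\infty(\Omega)$ the function $f=\xi\omega\in L^2_{t,x}$ has bounded initial value and solves
\[
(\pa_t-\nu\Delta)f+\dv(uf)=\omega(u\cdot\nabla\xi+\nu\Delta\xi)-2\nu\dv(\omega\nabla\xi).
\]
For $4/3<p<\infty$ the operator $f\mapsto(\pa_t-\nu\Delta)^{-1}\dv(uf)$ has norm at most $C_{p,\nu}\|u\|_{L^4_{t,x}}$ on $L^p_{t,x}$. This is small on a short time interval. A Neumann series gives $f\in L^4_{t,x}$, and then $f\in L^{10}_{t,x}$ with a smaller cutoff. So $u\omega\in L^5_{t,x}$ locally in $x$, and Duhamel's formula shows that $\omega$ is locally bounded. The bound on $u$ follows from the div-curl estimate.
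\end{proof}

\section{Stokes Estimates}\label{sec:stokes}

In this section we study
\begin{equation}\label{stokes}
(\pa_t-\nu\Delta)\Delta\phi=\dv F,\qquad\phi(t)\in H^2_0(\Omega),\qquad\phi(0)=0 .
\end{equation}
This is the no-slip Stokes system for $\nabla^\perp\phi$ with force $F^\perp$. After composition with $\Phi_s$, its resolvent problem takes the form
\begin{equation}\label{res}
\lambda\,\mathfrak a_s(\phi,\xi)+\nu\,\mathfrak b_s(\phi,\xi)=\int H\cdot\nabla\bar\xi\qquad\text{for all }\xi\in H^2_0,
\end{equation}
where $\mathfrak a_s(\phi,\xi)=\int J_s\nabla_s\phi\cdot\nabla_s\bar\xi$ and $\mathfrak b_s(\phi,\xi)=\int J_s\Delta_s\phi\,\Delta_s\bar\xi$. For real $s$ the field $H$ is $\widehat F=J_sD\Phi_s^{-1}\wt F$. Only its divergence matters. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm.

\subsection{The Weighted Resolvent}

Fix a small $r_1$ such that each circle of radius $r<r_1$ about a vertex meets $\Omega$ in one arc, of angle at most $8\pi/15$. Wirtinger's inequality on these arcs gives
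\begin{equation}\label{wirt}
\|f/r\|_{L^2(\{r<r_1\})}\le\tfrac8{15}\|\nabla f\|,\qquad f\in H^1_0 .
\end{equation}
Let $\bar r$ be a smooth concave nondecreasing function of $r$, equal to $r$ for $r\le r_1/2$ and constant for $r\ge r_1$. For $R>0$ put
\[
\mu_R=R^{-3/2}(1+\bar r^2/R^2)^{-7/8},\qquad\gamma=\nabla\log\mu_R .
\]
Concavity gives $r\bar r'\le\bar r$, and therefore
\begin{equation}\label{gamma}
|\gamma|\le\frac7{4r}\one_{\{r<r_1\}},\qquad|\gamma|\les\frac1R,\qquad|\gamma|^2+|\nabla\gamma|\les\frac1{Rr}.
\end{equation}
Since $7/4>3/2$, summing over dyadic values of $r/R$ gives
\begin{equation}\label{equiv}
\|f\|_{X_t}\approx\ep^{-1/2}\sup_{R\ge\ep}\|\mu_Rf\| .
\end{equation}

\begin{lemma}\label{lem:res}
If $s_0$ is small, there is $\Lambda\ge1$ with the following property. Let $R>0$, $|s|\le2s_0$, $|\arg\lambda|\le\frac\pi2+\frac1{100}$ and $|\lambda|\ge\Lambda\nu/R^2$. For $H\in L^2$, problem \eqref{res} has a unique solution $\phi=\mathcal R_s(\lambda)H$. It is holomorphic in $(s,\lambda)$, and
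\[
|\lambda|\,\|\mu_R\nabla\phi\|+\sqrt{\nu|\lambda|}\,\big(\|\mu_R\nabla^2\phi\|+\|\mu_R\nabla\phi/d\|\big)\les\|\mu_RH\| .
\]
\end{lemma}

\begin{proof}
Set $f=\mu_R\phi$ and $\xi=\mu_Rf$. By \eqref{wirt} and \eqref{gamma}, $\|\gamma f\|\le\frac{14}{15}\|\nabla f\|$. We have
\[
\mathfrak a_s(\phi,\xi)=\int A_s(\nabla f-\gamma f)\cdot(\nabla\bar f+\gamma\bar f),\qquad A_s=J_sD\Phi_s^{-1}D\Phi_s^{-T}=I+O(s).
\]
At $s=0$ the real part is $\|\nabla f\|^2-\|\gamma f\|^2\ge\frac{29}{225}\|\nabla f\|^2$. For small $s_0$ it follows that
\[
\operatorname{Re}\mathfrak a_s\ge\tfrac1{10}\|\nabla f\|^2,\qquad|\mathfrak a_s|\le5\|\nabla f\|^2 .
\]
Hence $|\arg\mathfrak a_s|\le\frac\pi2-\frac1{50}$ and $|\arg(\lambda\mathfrak a_s)|\le\pi-\frac1{100}$. So, with an absolute constant $c>0$,
\begin{equation}\label{sector}
\big|\lambda\mathfrak a_s+\nu\|\Delta f\|^2\big|\ge c\big(|\lambda|\|\nabla f\|^2+\nu\|\Delta f\|^2\big).
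\end{equation}

By \eqref{Phi} and \eqref{gamma}, both $\mu_R\Delta_s\phi-\Delta f$ and $\mu_R^{-1}\Delta_s\bar\xi-\Delta\bar f$ are bounded pointwise by
\[
C|s|\big(|\nabla^2f|+|\nabla f|/r\big)+CR^{-1}\big(|\nabla f|+|f|/r\big).
\]
Hardy's inequality and the identity $\|\nabla^2f\|=\|\Delta f\|$ on $H^2_0$ yield
\[
\big|\mathfrak b_s(\phi,\xi)-\|\Delta f\|^2\big|\le Cs_0\|\Delta f\|^2+Cs_0^{-1}R^{-2}\|\nabla f\|^2,
\]
with $C$ independent of $s_0$. Choose $s_0$ small and then $\Lambda$ large. With \eqref{sector} we obtain
\[
|\lambda\mathfrak a_s(\phi,\xi)+\nu\mathfrak b_s(\phi,\xi)|\ge\tfrac c2\big(|\lambda|\|\nabla f\|^2+\nu\|\Delta f\|^2\big).
\]
The Lax--Milgram lemma, applied to the conjugated form, gives existence and uniqueness. The inverse of a holomorphic family of isomorphisms is holomorphic.

The right side of \eqref{res} is at most $2\|\mu_RH\|\|\nabla f\|$. Hence $|\lambda|\|\nabla f\|+\sqrt{\nu|\lambda|}\|\Delta f\|\les\|\mu_RH\|$. Finally, \eqref{gamma} and Hardy's inequality give
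\[
\|\mu_R\nabla\phi\|\le2\|\nabla f\|,\qquad\|\mu_R\nabla^2\phi\|+\|\mu_R\nabla\phi/d\|\les\|\Delta f\|+R^{-1}\|\nabla f\| .
\]
Since $\sqrt\nu/R\le|\lambda|^{1/2}$, the estimate follows.
\end{proof}

\subsection{The Duhamel Estimate}

\begin{lemma}\label{lem:duh}
Let $\phi$ solve \eqref{stokes} with $F\in L^1_tL^2$. Let $H$ be a power series whose sum has the same divergence as $\widehat F$ for real $|s|<s_0/3$. If the right side below is finite, then $v,\nabla v,v/d$ are admissible and
\[
\cE[\phi]\les\min\big\{T\|H\|_{X,2},\ \|tH\|_{X,3}\big\}.
\]
\end{lemma}

\begin{proof}
For $\theta>0$ set $S_s(\theta)=\frac1{2\pi i}\int e^{\lambda\theta}\mathcal R_s(\lambda)\,d\lambda$. The contour is the boundary of the set $\{|\lambda|\ge\Lambda/\theta,\ |\arg\lambda|\le\frac\pi2+\frac1{100}\}$. For $s=0$ this is the Stokes semigroup, written for stream functions. A change of variables gives, for real $s$,
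\[
\wt\phi(t)=\int_0^tS_s(t-t')H(t')\,dt' .
\]
If $\theta=t-t'$ and $R\ge\sqrt{\nu t}$, then Lemma \ref{lem:res} applies on the whole contour. By \eqref{equiv} and \eqref{Xfacts}, for any field $H_0$ the function $f=S_s(\theta)H_0$ satisfies
\[
\|\nabla f\|_{X_t}+\sqrt{\nu\theta}\,\big(\|\nabla^2f\|_{X_t}+\|\nabla f/d\|_{X_t}\big)\les(t'/t)^{1/4}\|H_0\|_{X_{t'}} .
\]
By \eqref{Phi}, the series $\wt v$, $\wt{\nabla v}$ and $\wt v/d$ are obtained from $\nabla\wt\phi$, $\nabla^2\wt\phi$ and $\nabla\wt\phi/d$ by bounded holomorphic multipliers. We apply Lemma \ref{lem:calc}(iv). The first bound follows from
\begin{equation}\label{gain}
\int_0^te^{-k\theta/T}d\theta\les\frac T{k+1},\qquad\int_0^t\Big(\frac t\theta\Big)^{1/2}e^{-k\theta/T}d\theta\les\frac T{(k+1)^{1/2}} .
\end{equation}
The second follows from $\int_0^t(t'/t)^{1/4}\big(t/(t-t')\big)^{1/2}\,dt'/t'\les1$.
\end{proof}

\subsection{Technical Lemma: Calculus of Power Series}

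\begin{lemma}\label{lem:calc}
Here ``holomorphic'' refers to $|s|\le2s_0$, and $0\le m,b\le3$.
\begin{itemize}
\item[(i)] A holomorphic function bounded by $1$ in $E_t$ has $\|\cdot\|_{E,m}\les1$. If $K_s(t):E_t\to E'_t$ is holomorphic with norm at most $1$, then $\|Kf\|_{E',m}\les\|f\|_{E,m}$.
\item[(ii)] We have $\|fg\|_{\infty,1}\le\|f\|_{\infty,1}\|g\|_{\infty,1}$. For positive weights $p,q$ independent of $s$,
\[
\|fg\|_{X,2}\les\|pf\|_{X,2}\|g/p\|_{\infty,0}+\|f/q\|_{\infty,0}\|qg\|_{X,2}.
\]
\item[(iii)] $\|\pa_sf\|_{E,m}\les\|f\|_{E,m+1}$.
\item[(iv)] If $K_s(t,t'):E_{t'}\to E'_t$ is holomorphic with norm at most $\mathsf K(t,t')$, then
\[
\Big\|\int_0^tK_s(t,t')f(t')\,dt'\Big\|_{E',m+b}\les\Theta\,\|f\|_{E,m},\qquad\Theta=\sup_{t,k}\,(k+1)^b\!\int_0^t\mathsf K(t,t')e^{-k(t-t')/T}dt' .
\]
If $E'=L^\infty$, one may bound the value at each $x$ by a function $\mathsf K(t,t',x)$ and include $x$ in the supremum defining $\Theta$.
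\end{itemize}
\end{lemma}

\begin{proof}
For (iv), Cauchy's estimate bounds the $i$-th coefficient of $K_s$ by $(2s_0)^{-i}\mathsf K$. Put $A_j=s_0^j\sup_te^{-jt/T}\|f_j\|_{E_t}$. The $k$-th coefficient of the integral, multiplied by $s_0^ke^{-kt/T}$, is at most
\[
\Theta\sum_{j\le k}2^{j-k}(j+1)^{-b}A_j .
\]
Multiply by $(k+1)^{m+b}$ and sum, using $k+1\le(j+1)(k-j+1)$. The same computation proves (i) and the first part of (ii). The second part of (ii) follows from $(k+1)^2\le2(j+1)^2+2(k-j+1)^2$. For (iii), use $(\pa_sf)_k=(k+1)f_{k+1}$ and $e^{t/T}\le e$.
\end{proof}

\section{Boundary Layer Estimates}\label{sec:layer}

We assume \eqref{boot} and regard $\Psi,U,L,g$ as given. In this section $\phi$ is an \emph{arbitrary} element of $\mathbb B$, the functions $V,\varpi,u,\psi$ are defined from it by \eqref{unknowns}, and $N=1+\|\phi\|_{\mathbb B}$. Equation \eqref{eqB} becomes
\begin{equation}\label{fixed}
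\phi=\phi_*+\cN(\phi),
\end{equation}
where $\phi_*$ and $\cN(\phi)$ solve \eqref{stokes} with, respectively,
\[
F=\nabla(\pa_t-\nu\Delta)L+F_g\qquad\text{and}\qquad F=-\varpi u .
\]
Here $F_g=g_1+\nabla\Delta_D^{-1}g_0$. We use Lemma \ref{lem:calc}(i) without comment to discard bounded holomorphic factors such as $D\Phi_s$, $\wt\tau$ and $\wt a$.

\subsection{Bounds on the Building Blocks}

Two auxiliary norms measure a function on normal segments and on the balls $B_x$:
\[
\|f\|_{P_t}=\sup_\sigma\frac{\ell^{1/2}\|f(\sigma,\cdot)\|_{L^2(0,2\ell)}}{\ep^{1/2}(\ell+\ep)^{3/2}},\qquad
\|f\|_{Z_t}=\sup_{x\in\Omega}\frac{\|f\|_{L^2(B_x)}}{\ep\rho\,(1+Y)^{1/2}} .
\]
The first supremum runs over all the arcs.

\begin{lemma}\label{lem:sob}
For admissible $f$ we have $\|\wt f\|_{P,1}\les\|\one_{\Sigma_3}\wt f\|_{X,2}$, and the same holds with $\rho\wt f$ on both sides. Moreover, $\|\wt f\|_{Z,1}\les\|\wt f\|_{X,2}$.
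\end{lemma}

\begin{proof}
The rectangle $\mathcal Q=\{|\sigma'-\sigma|<\ell(\sigma),\ 0<z<2\ell(\sigma)\}$ lies in $\Sigma_3$, and $r\approx\ell(\sigma)$ on it. There $\ell\pa_\sigma f_k=(k+1)f_{k+1}+k\ell'f_k$. The Sobolev inequality in $\sigma$ gives
\[
\|f_k(\sigma,\cdot)\|_{L^2(0,2\ell)}\les\ell^{-1/2}(k+1)\big(\|f_k\|_{L^2(\mathcal Q)}+\|f_{k+1}\|_{L^2(\mathcal Q)}\big).
\]
Since $\|\cdot\|_{L^2(\mathcal Q)}\les\ep^{1/2}(\ell+\ep)^{3/2}\|\cdot\|_{X_t}$ and $\rho\approx\ell+\ep$ on $\mathcal Q$, the first two claims follow.

If $B_x\subset\Sigma_1$, then $\sigma$ ranges over an interval of length $O(d)$ on $B_x$, so
\[
\|f_k\|_{L^2(B_x)}\les(d/r)^{1/2}\ep^{1/2}\rho^{3/2}\|f_k\|_{P_t}.
\]
We conclude using $d\rho/r\le d+\ep$. If $B_x\not\subset\Sigma_1$, then $\rho\les d+\ep$ by \eqref{cone}, and the bound $\|f_k\|_{L^2(B_x)}\les\ep^{1/2}\rho^{3/2}\|f_k\|_{X_t}$ is enough.
\end{proof}

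\begin{lemma}\label{lem:blocks}
Each of the following quantities is $O(N)$:
\begin{align*}
&\text{\rm(a)}\ \ \|(\rho/r)\wt V\|_{X,2}, &&\text{\rm(e)}\ \ \|\wt V/\rho\|_{\infty,1},\\
&\text{\rm(b)}\ \ \|(d+\ep)\wt\varpi\|_{X,2}, &&\text{\rm(f)}\ \ \|\mm\,\wt\varpi\|_{\infty,1},\\
&\text{\rm(c)}\ \ \|\one_{\Sigma_3}\,\rho\,\wt{\pa_\tau V}\|_{X,2}, &&\text{\rm(g)}\ \ \|\one_{\Sigma_3}(r/\rho)\wt{\pa_\tau V}\|_{\infty,0},\\
&\text{\rm(d)}\ \ \|\one_{\Sigma_3}(\rho/d)\wt{V_n}\|_{X,2}, &&\text{\rm(h)}\ \ \|\one_{\Sigma_2}\wt{V_n}/(d+\ep)\|_{\infty,1}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{Lbound} and \eqref{Xfacts}, the lift $L$ contributes $O(1)$ to (a), (b), (e) and (f). It also contributes $O(1)$ to $\|\wt V\|_{X,3}+\|\ep\wt{\nabla V}\|_{X,5/2}$, which is therefore $O(N)$. For those four bounds it remains to treat $v=\nabla^\perp\phi$ and $w=\Delta\phi$.

\emph{Bounds (a) and (f).} These follow from the definitions and from $\rho/r\le1+\ep/d$.

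\emph{Bound (b).} Where $Y\le\sqrt{k+1}$, we have $(d+\ep)|w_k|\le2\sqrt{k+1}\,\ep|w_k|$. This part is controlled by $\|\ep\wt{\nabla v}\|_{X,5/2}$. Where $Y>\sqrt{k+1}$, we have
\[
(d+\ep)|w_k|\le2\rho\,e^{-W/2}\,e^{-\kappa k/2}\,\|\mm w_k\|_{L^\infty}.
\]
By \eqref{Xfacts} this part is controlled by $\cW[\phi]$. The factor $e^{-\kappa k/2}$ makes up for the lower level of regularity in $\cW$.

\emph{Bound (c).} Write $\rho=r+\ep$. For the first part use $\ell\wt{\pa_\sigma V}=\pa_s\wt V$ and Lemma \ref{lem:calc}(iii). The second part is controlled by $\ep\wt{\nabla V}$.

\emph{Bounds (d) and (h).} Since $\dv V=0$, we have $\pa_zV_n=-\tau\cdot\pa_\tau V$. Also $V_n=0$ at $z=0$. By \eqref{ds},
\[
\wt{V_n}(\sigma,z)=-\int_0^z\wt\tau\cdot\wt{\pa_\tau V}(\sigma,z')\,dz'\qquad\text{on }\Sigma_3 .
\]
Hardy's inequality on each normal segment reduces (d) to (c). For (h), the Cauchy--Schwarz inequality shows that for any $f$ and $d<2\ell$,
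\[
\Big|\int_0^df\,dz'\Big|\les(\ep\,d\rho/r)^{1/2}\|\rho f\|_{P_t}\le(d+\ep)\|\rho f\|_{P_t}.
\]
Now use Lemma \ref{lem:sob} and (c).

\emph{Bounds (e) and (g).} Let $\xi_x\in C_c^\infty(B_x)$ be equal to $1$ on $B(x,d/4)$, with $|\nabla^j\xi_x|\les d^{-j}$. For real $s$, recover the compactly supported field $(\xi_x\circ\Phi_s^{-1})v$ from its divergence and curl, using the kernel $\mathsf z/(2\pi\,\mathsf z\cdot\mathsf z)$. Then change variables. Since $B_x$ is convex, \eqref{Phi} gives
\begin{equation}\label{zz}
\mathsf z:=\Phi_s(x)-\Phi_s(y)=(I+O(s))(x-y),\qquad\operatorname{Re}(\mathsf z\cdot\mathsf z)\ge\tfrac34|x-y|^2
\end{equation}
for $y\in B_x$ and complex $|s|\le2s_0$. Therefore
\[
\wt v(x)=\int_{B_x}\big(K_1\wt w+K_2\wt v\big)\,dy,\qquad|K_1|\les|x-y|^{-1},\quad|K_2|\les d^{-2},
\]
with kernels holomorphic in $s$. Applied to a pair of coefficients $(w_k,v_k)$, this operator gives at most a constant times
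\[
d\|w_k\|_{L^\infty(B_x)}+d^{-1}\|v_k\|_{L^2(B_x)}\les\rho\,\|\mm w_k\|_{L^\infty}+\rho\,\|(1+\ep/d)v_k\|_{Z_t}.
\]
The function $(1+\ep/d)v$ is admissible because $\Phi_s$ preserves $d$. So Lemma \ref{lem:sob} gives (e). Finally, (g) follows from (e), \eqref{ds} and Lemma \ref{lem:calc}(iii).
\end{proof}

\subsection{The Velocity Estimate}

\begin{lemma}\label{lem:vel}
We have $\cE[\phi_*]\les1$ and $\cE[\cN(\phi)]\les TN^2$.
\end{lemma}

\begin{proof}
\textbf{Step \# 1: The source.} The map $\Phi_s$ is the identity near $\supp g$, so $\widehat{F_g}$ and $F_g$ have the same divergence. By \eqref{gbound}, $\|F_g\|_{X_t}\le\ep^{-2}\|F_g\|_{L^2}\les1$. For $F=\nabla(\pa_t-\nu\Delta)L$, the bounds \eqref{Lbound} and \eqref{Xfacts} give $\|t\widehat F\|_{X,3}\les1$. Lemma \ref{lem:duh} yields $\cE[\phi_*]\les1$.

\textbf{Step \# 2: Removing a gradient.} For $F=-\varpi u$ we have $\widehat F=-\wt\varpi\nabla^\perp\wt\psi$. In the layer this field is too large by a factor $\rho/\ep$, so we first subtract a divergence-free field.

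On $\Sigma_4$ we have $\curl U=0$ and $\curl u=\varpi$. Put $\Pi=V\cdot(U+V/2)$. Subtracting $U\cdot\nabla U=\nabla|U|^2/2$ from $u\cdot\nabla u=\nabla|u|^2/2-\varpi\nabla\psi$, we find
\[
\varpi\nabla\psi=\nabla\Pi-Q,\qquad Q=u\cdot\nabla V+V\cdot\nabla U .
\]
The relations $\dv V=0$ and $\curl V=\varpi$ give $\pa_zV=-(\pa_\tau V)^\perp-\varpi\tau$. Hence
\[
Q=u_\tau\,\pa_\tau V-u_n(\pa_\tau V)^\perp-u_n\varpi\,\tau+V\cdot\nabla U .
\]
The field $\nabla^\perp(\chi\wt\Pi)$ is divergence free. We may therefore apply Lemma \ref{lem:duh} with $H=-H_1^\perp$, where
\[
H_1=\wt\varpi\nabla\wt\psi-\nabla(\chi\wt\Pi)=(1-\chi)\,\wt\varpi\,D\Phi_s^T\wt{\nabla\psi}-\wt\Pi\,\nabla\chi-\chi\,D\Phi_s^T\wt Q .
\]

\textbf{Step \# 3: Products.} We claim that $\|H_1\|_{X,2}\les N^2$. Recall that $r\les d$ on the support of $1-\chi$, that $|\nabla\chi|\les1/r$, and that $\chi=0$ outside $\Sigma_2$. By \eqref{Ubound}, the terms containing $U$ are controlled as follows:
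\begin{itemize}
\item $(1-\chi)\wt\varpi\wt U$ and $\chi\wt{U_n}\wt\varpi$ by (b);
\item $\nabla\chi\,\wt V\cdot\wt U$ and $\chi\wt V\cdot\wt{\nabla U}$ by (a);
\item $\chi\wt U\,\wt{\pa_\tau V}$ by (c).
\end{itemize}
For the quadratic terms we use Lemma \ref{lem:calc}(ii). Its two summands are controlled by the following pairs from Lemma \ref{lem:blocks}:
\[
\begin{array}{c|c|c}
\text{term}&\text{first factor in }X&\text{second factor in }X\\\hline
(1-\chi)\,\wt\varpi\,\wt V&\text{(b), (e)}&\text{(f), (a)}\\
r^{-1}\,\wt V\,\wt V&\text{(a), (e)}&\text{(e), (a)}\\
\chi\,\wt V\,\wt{\pa_\tau V}&\text{(a), (g)}&\text{(e), (c)}\\
\chi\,\wt{V_n}\,\wt\varpi&\text{(d), (f)}&\text{(h), (b)}
\end{array}
\]
This proves the claim, and Lemma \ref{lem:duh} gives $\cE[\cN(\phi)]\les TN^2$.
\end{proof}

\subsection{The Vorticity Estimate}

\begin{lemma}\label{lem:vort}
We have $\cW[\phi_*]\les1$ and $\cW[\cN(\phi)]\les TN^2$.
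\end{lemma}

\begin{proof}
Let $w$ be either $\Delta(\phi_*-L)$ or $\Delta\cN(\phi)$. Then
\[
(\pa_t-\nu\Delta)w=f\ \text{ in }\Omega,\qquad f=g\quad\text{or}\quad f=-\dv(\varpi u),
\]
respectively. By Lemma \ref{lem:vel}, \eqref{Lbound} and Lemma \ref{lem:sob}, we have $w\in L^2_{t,x}$, $w(t)\to0$ in distributions as $t\to0$, and
\begin{equation}\label{wZ}
\|\ep\wt w\|_{Z,1}\les1\qquad\text{or}\qquad\|\ep\wt w\|_{Z,1}\les TN^2,
\end{equation}
respectively. We must prove the same bounds for $\|\mm\wt w\|_{\infty,1}$. This is enough, since $\mm|\wt{\Delta L}|\les1$. Note that $w$ is continuous in $(0,T_*]\times\Omega$, because $g_0$, $g_1$ and $\varpi u$ are locally bounded.

\textbf{Step \# 1: Local representation.} Fix $(t,x)$. In this proof, $d,r,\ep,\rho,Y$ without arguments are evaluated at $(t,x)$. Put $\theta=t-t'$ and $q=\nu/d^2$, so that $qt=Y^{-2}$. Let $\lambda=q$ if $Y\le1$, and $\lambda=0$ if $Y>1$. With $\xi_x$ and $\mathsf z$ as in the proof of Lemma \ref{lem:blocks}, set
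\[
G=\frac1{4\pi\nu\theta}\exp\Big(-\frac{\mathsf z\cdot\mathsf z}{4\nu\theta}\Big),\qquad\Xi(t',y)=e^{-\lambda\theta}\,G\,\xi_x(y).
\]
For real $s$, test the equation with $\Xi\circ\Phi_s^{-1}$ and change variables. This gives
\begin{equation}\label{rep}
\wt w(t,x)=\int_0^t\!\!\int_{B_x}\mathcal C\,\wt w\,dy\,dt'+\int_0^t\langle f,\Xi\circ\Phi_s^{-1}\rangle\,dt',
\end{equation}
where
\[
\mathcal C=J_se^{-\lambda\theta}\big(2\nu\nabla_sG\cdot\nabla_s\xi_x+\nu G\Delta_s\xi_x+\lambda G\xi_x\big).
\]
By \eqref{zz}, these kernels are holomorphic in $|s|\le2s_0$, and
\[
|G|+\sqrt{\nu\theta}\,|\nabla_yG|\les(\nu\theta)^{-1}e^{-|x-y|^2/(8\nu\theta)}.
\]
We compare coefficients in \eqref{rep} and apply the pointwise form of Lemma \ref{lem:calc}(iv) to each term.

\textbf{Step \# 2: The commutator.} The derivatives of $\xi_x$ are supported in $\{|x-y|\ge d/4\}$, and $|\Delta_s\xi_x|\les d^{-2}$. Hence
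\[
\|\mathcal C\|_{L^2_y}\les\frac1d\Big(\frac q\theta\Big)^{1/2}\times\begin{cases}e^{-q\theta},&Y\le1,\\ e^{-Y^2/200},&Y>1.\end{cases}
\]
By the definition of $Z_{t'}$,
\[
\|w_k(t')\|_{L^2(B_x)}\le\rho\,(1+Y)^{1/2}(t/t')^{1/4}\,\|\ep(t')w_k(t')\|_{Z_{t'}} .
\]
After multiplication by $\mm(t,x)$, the constant $\Theta$ for this term, with $b=0$, is at most a constant times
\[
\int_0^t\Big(\frac q\theta\Big)^{1/2}e^{-q\theta}\Big(\frac t{t'}\Big)^{1/4}dt'
\qquad\text{or}\qquad
Y^{1/2}e^{(\kappa-1/200)Y^2}\int_0^t\Big(\frac q\theta\Big)^{1/2}\Big(\frac t{t'}\Big)^{1/4}dt' .
\]
The first expression is bounded, as one sees by splitting the integral at $t'=t/2$. The second is bounded because its integral is $O(1/Y)$. So the commutator contributes $O(\|\ep\wt w\|_{Z,1})$, which is controlled by \eqref{wZ}.

\textbf{Step \# 3: The gain from the weight.} For $y\in B_x$ we have $d(y)\ge d/2$, and therefore
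\[
\frac{d^2}t-\frac{d(y)^2}{t'}\le\frac{2d|x-y|}t-\frac{d^2\theta}{4t^2}\le\frac{8|x-y|^2}\theta-\frac{d^2\theta}{8t^2}.
\]
Since $\rho(t',y)\les\rho$, it follows that
\[
\frac{\mm(t,x)}{\mm(t',y)}\les\exp\Big(\frac{8\kappa|x-y|^2}{\nu\theta}-\frac{\kappa Y^2\theta}{8t}\Big).
\]
As $8\kappa<1/8$, we obtain
\begin{equation}\label{ker}
\int\frac{\mm(t,x)}{\mm(t',y)}|\Xi|\,dy\les1,\qquad
\int\frac{\mm(t,x)}{\mm(t',y)}|\nabla_y\Xi|\,dy\les\frac{e^{-\kappa Y^2\theta/(8t)}}{\sqrt{\nu\theta}} .
\end{equation}
For the term with $\nabla\xi_x$ we used $d^{-1}\min\{1,d^2/(\nu\theta)\}\le(\nu\theta)^{-1/2}$. The second kernel satisfies
\begin{equation}\label{flux}
(d+\ep)\int_0^t\frac{e^{-\kappa Y^2\theta/(8t)}}{\sqrt{\nu\theta}}\,d\theta\les\ep(1+Y)\,\frac{\sqrt{t/\nu}}{1+Y}=t .
\end{equation}
Thus a flux of size $(d+\ep)/\mm$ costs a factor $T$ and no derivative.

On $\supp g$ we have $W\le\delta^2/(40\ep^2)$. So \eqref{gbound} gives $\mm(|g_0|+|g_1|)\les\ep$ at every point and time. Also $\langle g,\Xi\circ\Phi_s^{-1}\rangle=\int(g_0\Xi-g_1\cdot\nabla\Xi)\,dy$. By \eqref{ker} and \eqref{flux}, this term contributes $O(T)$. We have proved that $\cW[\phi_*]\les1$.

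\textbf{Step \# 4: Transport.} For $f=-\dv(\varpi u)$ we have
\[
\langle f,\Xi\circ\Phi_s^{-1}\rangle=\int\wt\varpi\,\nabla^\perp\wt\psi\cdot\nabla\Xi\,dy .
\]
By (e), (f), (h) and \eqref{Ubound},
\begin{equation}\label{prod}
\big\|\mm\,\wt\varpi\,\wt u/\rho\big\|_{\infty,1}+\big\|\one_{\Sigma_2}\,\mm\,\wt\varpi\,\wt{u_n}/(d+\ep)\big\|_{\infty,1}\les N^2,
\end{equation}
where the weights inside the norms are functions of $(t',y)$.

Suppose first that $r<\ep$ or $B_x\not\subset\Sigma_1$. Then $\rho(t',y)\les d+\ep$ on $B_x$, by \eqref{cone}. So \eqref{ker}, \eqref{flux} and \eqref{prod} give a contribution $O(TN^2)$.

Suppose instead that $r\ge\ep$ and $B_x\subset\Sigma_1$. Pass to the coordinates $(\sigma,z)$, in which $\pa_\sigma\psi=au_n$ and $\pa_z\psi=-u_\tau$. Integrate by parts in $\sigma$ and use \eqref{ds}. The integral becomes
\[
\iint(1+s\ell')\Big[\wt\varpi\,\wt a\,\wt{u_n}\,\pa_z\Xi-\ell^{-1}\pa_s\big(\wt\varpi\,\wt{u_\tau}\big)\,\Xi\Big]\,d\sigma\,dz .
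\]
The first term contributes $O(TN^2)$, again by \eqref{ker}, \eqref{flux} and \eqref{prod}. In the second, $\rho(t',y)\les\ell$ on $B_x$. By \eqref{prod} and Lemma \ref{lem:calc}(iii),
\[
\|(\mm/\rho)\,\pa_s(\wt\varpi\,\wt{u_\tau})\|_{\infty,0}\les N^2 .
\]
Apply Lemma \ref{lem:calc}(iv) with $m=0$ and $b=1$, using the first bounds in \eqref{ker} and \eqref{gain}. This restores the lost derivative with a factor $T$. Hence $\cW[\cN(\phi)]\les TN^2$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:layer}}

By Lemmas \ref{lem:vel} and \ref{lem:vort}, there is $C_0$, independent of $\nu,T,T_*$, such that
\[
\|\phi_*\|_{\mathbb B}\le C_0,\qquad\|\cN(\phi)\|_{\mathbb B}\le C_0T(1+\|\phi\|_{\mathbb B})^2\quad\text{for all }\phi\in\mathbb B .
\]
The map $\cN$ is a polynomial of degree two, so $D\cN(\phi)\phi'=\frac12\big(\cN(\phi+\phi')-\cN(\phi-\phi')\big)$. Taking $\|\phi'\|_{\mathbb B}=1$ gives $\|D\cN(\phi)\|\le C_0T(2+\|\phi\|_{\mathbb B})^2$. If $C_0T(C_0+3)^2\le1/2$, the right side of \eqref{fixed} is a contraction on the ball of radius $C_0+1$. Let $\phi^\sharp$ be its fixed point, and let $u^\sharp=U+\nabla^\perp(\phi^\sharp-L)$.

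It remains to identify $u^\sharp$ with the Leray solution $u$. The coefficient $k=0$ of $\cE[\phi^\sharp]$, together with \eqref{Lbound}, gives
\[
\|u^\sharp-U\|_{L^2}+\ep\|\nabla(u^\sharp-U)\|_{L^2}\les\ep^{1/2}.
\]
Hence $u^\sharp\in L^\infty_tL^2\cap L^2_tH^1_0$, and $u^\sharp(t)\to u_0$ in $L^2$ as $t\to0$. Each of $u$ and $u^\sharp$ satisfies \eqref{eqB}, with $\varpi$ equal to its curl minus $\omega_I$, and with the same $\omega_I$ and $g$. Since $\Omega$ is simply connected, their difference $e=u-u^\sharp$ solves, for some pressure $p_e$,
\[
\pa_te-\nu\Delta e+u^\sharp\cdot\nabla e+e\cdot\nabla u-\omega_Ie^\perp+\nabla p_e=0,\qquad e(0)=0 .
\]
The term $\omega_Ie^\perp$ does no work. Ladyzhenskaya's inequality gives
\[
\frac d{dt}\|e\|_{L^2}^2\le C\nu^{-1}\|\nabla u\|_{L^2}^2\|e\|_{L^2}^2,
\]
so $e=0$. Thus the function $\phi$ built from the Leray solution is $\phi^\sharp$, and $\|\phi\|_{\mathbb B}\le C_0+1$. The pointwise bounds in \eqref{layer} are the coefficients $k=0$ of (e) and (f). All three bounds extend from almost every $t$ to every $t$ by continuity of $u$ in $L^2$. \qed

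\end{document}
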